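\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\HH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\tot}{\mathrm{tot}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\eop}{\hfill$\square$\medskip}

\title{Asymptotic completeness of relativistic\\ $N$-body Schr\"odinger operators in the front form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ massive particles in $\R^d$, any two of which are governed in their rest frame by a relativistic Schr\"odinger operator $\sqrt{-\Delta+m_j^2}+\sqrt{-\Delta+m_l^2}+V_{jl}$ with a real Schwartz potential. The pairs are combined into one Hamiltonian in Dirac's front form. Under a positivity condition on the energy, we prove that the channel wave operators exist and are asymptotically complete, for every $N$ and $d$ and at all energies. The potentials may be attractive, and no condition is placed on the eigenfunctions, thresholds or resonances of the subsystems. The proof rests on a convex function of Graf's type in which the masses are replaced by light-front momenta.
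\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with the scattering theory of $N$ relativistic particles, any two of which are described in their common rest frame by the relativistic Schr\"odinger operator
\begin{equation}\label{pair}
M_{jl}=\sqrt{-\Delta+m_j^2}+\sqrt{-\Delta+m_l^2}+V_{jl}(r),\qquad r\in\R^d .
\end{equation}
We shall show that every state of the system breaks up, for large times, into freely moving bound clusters.

For a single operator of this type the scattering theory is well developed; see Simon \cite{Si} and Ben-Artzi and Nemirovsky \cite{BN}. Umeda \cite{Um} constructed the generalized eigenfunctions of the massless operator $\sqrt{-\Delta}+V$ and found their behavior at infinity, as a step toward an expansion theorem. For three or more particles, the counterpart of an expansion theorem is asymptotic completeness. With quadratic kinetic energy it was proved by Sigal and Soffer \cite{SS}, Graf \cite{Gr} and Derezi\'nski \cite{De93}.

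With non-quadratic kinetic energy and $N\ge3$ it is recorded as an open problem by Dybalski and G\'erard \cite{DyG} and by Kruse \cite{Kr}. Let us recall the partial results. Derezi\'nski \cite{De90} and G\'erard \cite{Ge} proved Mourre estimates under structural conditions. Zielinski \cite{Zi} treated charge transfer models. Breeling and Soffer \cite{BS} treated a three-body model at negative energies, and Soffer and Wu \cite{SW} treated three particles under hypotheses on the thresholds, embedded eigenvalues and decay properties of the two-body subsystems.

The difficulty lies in the motion of bound clusters. The Hamiltonian
\begin{equation}\label{instant}
\sum_j\sqrt{-\Delta_j+m_j^2}+\sum_{j<l}V_{jl}(x_j-x_l)
\end{equation}
has no boost symmetry. Hence it does not describe a moving pair by (\ref{pair}), and the energy of a bound cluster is an unknown function of its momentum. In relativistic few-body physics this defect is commonly removed by combining the operators (\ref{pair}) in Dirac's front form \cite{Di,Te,BKT,KP}. We now describe the resulting Hamiltonian.

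Write the energy-momentum of a particle as $(p^0,p^1,k)$, $k\in\R^{d-1}$. The momentum variable is
\[
\xi=(q,k)\in\M:=(0,\infty)\times\R^{d-1},\qquad q=(p^0+p^1)/\sqrt2,
\]
and the evolution is generated by $(p^0-p^1)/\sqrt2$. Thus we set
\[
\HH=L^2(\M^N),\qquad h_j=\frac{|k_j|^2+m_j^2}{2q_j},\qquad H_0=\sum_jh_j .
\]
A cluster is a non-empty set $C\subset\{1,\dots,N\}$. Its external variable $\xi_C$ and its internal variables $\eta_j,\kappa_j$ $(j\in C)$ are defined by
\begin{equation}\label{coord}
\xi_C=(q_C,k_C)=\sum_{j\in C}\xi_j,\qquad \xi_j=\eta_j\xi_C+(0,\kappa_j).
\end{equation}
The Jacobian is $q_C^{|C|-1}$. Multiplying by its square root, we identify $L^2(\M^C)$ with $L^2(\M)\otimes\HH^C$, where $\HH^C$ is the $L^2$-space of the internal variables.

For a pair $C=\{j,l\}$ we replace $(\eta_j,\kappa_j)$ by the relative momentum in the rest frame. This is $p=(p_1,\kappa_j)\in\R^d$, where
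\begin{equation}\label{eta}
\eta_j=\frac{\omega_j+p_1}{\omega_j+\omega_l},\qquad
\eta_l=\frac{\omega_l-p_1}{\omega_j+\omega_l},\qquad \omega_j=\sqrt{|p|^2+m_j^2}.
\end{equation}
Then $h_j+h_l=(|k_{jl}|^2+(\omega_j+\omega_l)^2)/(2q_{jl})$. With $r=i\nabla_p$, the operator (\ref{pair}) acts in $\HH^{\{j,l\}}\simeq L^2(\R^d)$. We define
\[
W_{jl}=\frac{M_{jl}^2-(\omega_j+\omega_l)^2}{2q_{jl}},\qquad
H_C=\sum_{j\in C}h_j+\sum_{j<l\in C}W_{jl},\qquad H=H_{\{1,\dots,N\}}.
\]
If $j,l\in C$, then $p$ depends only on the internal variables of $C$, and $q_{jl}=(\eta_j+\eta_l)q_C$. Therefore
\begin{equation}\label{mass}
H_C=\frac{|k_C|^2+M_C^2}{2q_C},\qquad
M_C^2=\sum_{j\in C}\frac{|\kappa_j|^2+m_j^2}{\eta_j}
+\sum_{j<l\in C}\frac{M_{jl}^2-(\omega_j+\omega_l)^2}{\eta_j+\eta_l},
\end{equation}
where $M_C^2$ acts in $\HH^C$. So every bound cluster obeys the relativistic relation between energy, momentum and mass.

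\medskip
\noindent{\bf Assumption.} All masses $m_j$ are positive, all $V_{jl}\in{\cal S}(\R^d)$ are real, and there is $c>0$ such that
\begin{equation}\label{pos}
H_C\ge c\sum_{j\in C}h_j\quad\text{for every cluster }C .
\end{equation}

Since $|W_{jl}|\lesssim h_j+h_l$ as forms, $H_C$ is then selfadjoint, and $M_C^2$ is bounded below by a positive constant. A condition like (\ref{pos}) is natural: $H$ is unitarily equivalent to $\lambda H$ for every $\lambda>0$, so it is semibounded only if it is non-negative. The condition holds, for instance, if $\|V_{jl}\|_\infty<(m_j+m_l)/(2N-2)$, because $W_{jl}\ge-2\|V_{jl}\|_\infty(m_j+m_l)^{-1}(h_j+h_l)$. This bound does not restrict the sign or the range of the potentials, so the clusters may have as many bound states as one likes.

For a partition $a$ of $\{1,\dots,N\}$ into clusters, put $H_a=\sum_{C\in a}H_C$. Let $\Pi_a$ be the product, over $C\in a$, of the projections onto the pure point subspaces of $M_C^2$.

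\begin{thm}\label{main}
Let $N\ge1$ and $d\ge1$. The limits
\[
\Omega_a^\pm=\mathop{\text{\rm s-lim}}_{t\to\pm\infty}e^{itH}e^{-itH_a}\Pi_a
\]
exist, and $\HH=\bigoplus_a\Ran\Omega_a^+=\bigoplus_a\Ran\Omega_a^-$. In particular, the scattering operator is unitary, and the squared mass operator $M^2$ of the whole system has no singular continuous spectrum.
\end{thm}

We know of no earlier completeness theorem for an arbitrary number of relativistic particles that can form moving bound clusters. The limits of the result should also be stated. It does not settle the problem for (\ref{instant}), and it does not cover zero masses. For $d=1$ the model is invariant under the full Poincar\'e group. For $d\ge2$ it is invariant under the translations and under the $d$ boosts that preserve the light front. Full rotation invariance for $N\ge3$ requires in general additional many-body forces (see \cite{CP}), which we do not include.

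The proof starts from the velocity of a cluster,
\begin{equation}\label{vel}
u_C=\nabla_{\xi_C}H_C=q_C^{-1}(-H_C,\,k_C).
\end{equation}
Both $q_C$ and $q_Cu_C$ are additive and conserved, and $q_C>0$. They can therefore take over the roles of mass and momentum in Graf's convexity argument. In the transverse directions this is the Galilean analogy of Susskind \cite{Su}. We use it in the longitudinal direction as well. The new difficulty is that the ``masses'' $q_j$ are dynamical: they commute neither with the positions nor with the interactions, and they can be arbitrarily small. We overcome it by showing that an isolated cluster is never light, and by letting the convex function depend only on the totals over isolated clusters.

The paper is organized as follows. Section 2 contains the facts needed about the interactions. Section 3 sets up a calculus for functions of the positions. The convex function is constructed in Section 4, and its Heisenberg derivatives are computed in Section 5. In Section 6 we obtain the asymptotic velocities, following the scheme of \cite{Gr,De93,DG}. In Section 7 we identify the states in which all these velocities agree. Section 8 completes the proof.

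\medskip
\noindent{\bf Notation.} We write $\xi_\tot=(q_\tot,k_\tot)=\sum_j\xi_j$, and, for $E>1$,
\[
\one_E=\one(H\le E)\,\one(q_\tot\le E).
\]
The corresponding projections for $H_a$ or $H'$ are $\one^a_E$ or $\one'_E$. We regard $\HH$ as a subspace of $L^2(\R^{dN})$, on which the positions $Z_j=i\nabla_{\xi_j}$ are commuting selfadjoint operators. Operators on $\HH$ are extended by zero. The variable $y=(y_1,\dots,y_N)\in\R^{dN}$ stands for $Z/t$. We write $F''[v]$ for the Hessian of $F$ in $y$, evaluated at $(v,v)$. A partition \emph{splits} a pair if it places its members in different clusters.

Each $H_b$ is itself a Hamiltonian satisfying the Assumption, with some potentials equal to zero. Whatever is proved for $H$ thus holds for $H_b$. In Sections 3--6, $H$ and $H'$ may be any two of the operators $H_b$, possibly equal. A pair $\{j,l\}$ is called \emph{exceptional} if $W_{jl}$ occurs in exactly one of them.

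\section{Properties of the Hamiltonians}

In this section we show that the interactions are local, and that states of bounded energy decay rapidly in momentum space. Put
\[
\Lambda=\sum_j(q_j+q_j^{-1}+|k_j|^2),\qquad \HH^\infty=\bigcap_n\operatorname{Dom}(\Lambda^n).
\]
An operator $A$ is \emph{tempered} if $A$ and its formal adjoint map $\HH^\infty$ continuously into itself. It is \emph{local} if, in addition, all its iterated commutators $\operatorname{ad}_Z^\alpha A$ with components of $Z$ are tempered. Such commutators are computed on the functions whose derivatives all lie in $\HH^\infty$; local operators preserve this space. We say that $A$ \emph{binds} $\{j,l\}$ if $(Z_j-Z_l)^\alpha A$ is local for every $\alpha$.

The local operators form a $*$-algebra. It contains every smooth function of the momenta whose derivatives are bounded by powers of $\Lambda$. The operators that bind a given pair form a two-sided $*$-ideal in it.

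\begin{lem}\label{local}
$W_{jl}$ is local and binds $\{j,l\}$.
\end{lem}

\pf We use the coordinates $(\xi_{jl},p)$ for the pair. By (\ref{eta}), $\eta_j$ is comparable to $(1+|\kappa_j|^2+(p_1)_+^2)\langle p\rangle^{-2}$, and similarly for $\eta_l$. When only $p$ is varied, Peetre's inequality therefore gives
\begin{equation}\label{peetre}
f(p)/f(p')\lesssim\langle p-p'\rangle^4\qquad\text{for } f=q_j,\ q_l,\ H_0,\ \Lambda .
\end{equation}
The operator $W_{jl}$ is an integral operator in $p$, with kernel
\begin{equation}\label{kernel}
(2q_{jl})^{-1}w(p,p'),\qquad |\partial^\alpha w(p,p')|\lesssim\langle p\rangle\langle p-p'\rangle^{-n}\quad\text{for all }\alpha,n.
\end{equation}
Consider all integral operators in $p$ with smooth kernels $\tilde w(\xi_{jl};p,p')$ whose derivatives are bounded by a power of $\Lambda$ times a rapidly decreasing function of $p-p'$. They are tempered, by (\ref{peetre}) and Schur's test. Each of $Z_j,Z_l$ is the sum of $i\nabla_{\xi_{jl}}$ and a first order differential operator in $p$, whose coefficients and their derivatives are bounded by powers of $\Lambda$. Hence this class is stable under $\operatorname{ad}_Z$ and under multiplication by $Z_j-Z_l$. \eop

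\begin{lem}\label{reg}
$\Lambda^n\one_E$ is bounded for every $n$.
\end{lem}

\pf We work in the invariant subspace $q_\tot\le E$. We first treat the weight $w_0=\sum_jq_j^{-1}$, which satisfies $w_0\lesssim H_0$. Given $p_0>1$, choose $\theta$ so large that $\eta_j,\eta_l\ge1/\theta$ whenever $|p|\le p_0$, for every pair. Put
\[
w_1=\max_C\ \theta^{|C|}/q_C ,
\]
which is comparable to $w_0$. Fix a pair $\{j,l\}$. If $|p|\le p_0$, $j\in C$ and $l\notin C$, then $q_C\ge q_{C\cup\{l\}}/\theta$. So the maximum may be restricted to the sets containing both or neither of $j,l$. It follows that $w_1$ does not depend on $p$ in the ball $|p|\le p_0$. Moreover, $w_1$ satisfies (\ref{peetre}) with a constant independent of $\theta$.

Let $n\ge0$ and $\varrho=\min(w_1,L)^n$. The kernel of $\varrho W_{jl}\varrho^{-1}-W_{jl}$ vanishes when $|p|,|p'|\le p_0$. By (\ref{kernel}) it is bounded by
\[
c_n\,p_0^{-1}q_{jl}^{-1}\langle p\rangle\langle p'\rangle\langle p-p'\rangle^{-d-1},
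\]
with $c_n$ independent of $p_0$ and $L$. Since $\langle p\rangle^2/q_{jl}\lesssim H_0$, Schur's test and (\ref{pos}) give, for large $p_0$,
\[
\operatorname{Re}\langle\varrho\psi,\varrho H\psi\rangle\ge\tfrac c2\|H_0^{1/2}\varrho\psi\|^2,\qquad\psi\in\Ran\one_E .
\]
Letting $L\to\infty$, we obtain $\|H_0^{1/2}w_0^n\psi\|\lesssim\|w_0^{n-1/2}H\psi\|$. Since $H\psi\in\Ran\one_E$, induction shows that $H_0^{1/2}w_0^n\one_E$ is bounded for all $n$.

Now let ${\cal X}^s$ be the space of those $\psi$ with $H_0^sw_0^n\psi\in\HH$ for all $n$. We have shown that $\Ran\one_E\subset{\cal X}^{1/2}$. By (\ref{peetre}), (\ref{kernel}) and the inequality $\langle p\rangle/q_{jl}\lesssim(H_0w_0)^{1/2}$, the operator $W_{jl}$ maps ${\cal X}^s$ into ${\cal X}^{s-1/2}$. The identity $H_0\psi=H\psi-\sum W_{jl}\psi$ then shows that $\Ran\one_E\subset{\cal X}^s$ implies $\Ran\one_E\subset{\cal X}^{s+1/2}$. Finally, $\Lambda\lesssim1+H_0$, and the closed graph theorem gives the lemma. \eop

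\section{Functions of the positions}

Functions of $Z/t$ do not preserve $\HH$, and the interactions are unbounded. The calculus of this section disposes of both problems. Its main result is Theorem \ref{shell}, which says that isolated clusters are never light.

The function $\Lambda^{-1}$, extended by zero, is Lipschitz continuous on $\R^{dN}$. For $t\ge1$, the weight $\Lambda_t=(\Lambda^{-1}+t^{-1})^{-1}$ therefore satisfies
\begin{equation}\label{slow}
\Lambda_t(\xi)\lesssim\langle\lambda\rangle\,\Lambda_t(\xi-\lambda/t).
\end{equation}
For a family $A=A_t$ of bounded operators on $L^2(\R^{dN})$, we write $A=O(t^{-\mu})$ if for every $n$ there is $n'$ such that
\[
\|\Lambda_t^nA\Lambda_t^{-n'}\|+\|\Lambda_t^nA^*\Lambda_t^{-n'}\|\lesssim t^{-\mu}.
\]
Exponents add under multiplication. We write $A\equiv B$ if $A-B=O(t^{-\mu})$ for all $\mu$. Lemma \ref{reg} shows that $\one_E=O(1)$, and that $A=O(t^{-\mu})$ implies $\|A\one_E\|\lesssim t^{-\mu}$. Conversely, interpolation gives
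\begin{equation}\label{interp}
A=O(1),\quad \|A\one_E\|\lesssim t^{-\mu}\quad\Longrightarrow\quad A\one_E=O(t^{-\mu+1/2}).
\end{equation}

Let $\chi_t=\chi(\Lambda/t)$, where $\chi\in C_0^\infty(\R)$ equals $1$ near $0$. Then $\chi_t\equiv1$, and $\partial_\xi^\alpha\chi_t\equiv0$ for $\alpha\ne0$. For tempered $A$ we have $\chi_tA\chi_t=O(1)$. Modulo $\equiv$, the map $A\mapsto\chi_tA\chi_t$ is multiplicative, and on local operators it commutes with $\operatorname{ad}_Z$. In relations involving $O(\cdot)$ or $\equiv$, we therefore write $A$ for $\chi_tA\chi_t$.

Let ${\cal B}$ be the algebra generated by the constants and the functions $\varphi(\ell y)$, where $\ell$ is a linear map and $\varphi\in C_0^\infty$. For $J\in{\cal B}$ we write $J$ also for $J(Z/t)$. A \emph{symbol} is a smooth function $F(q,y)$ with compact support in $[0,\infty)^N\times\R^{dN}$. If $F=\int\hat F(q,\lambda)e^{i\lambda\cdot y}d\lambda$, we put
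\[
\Op(F)\psi(\xi)=\one_{\M^N}(\xi)\int\hat F(q,\lambda)\,\psi(\xi-\lambda/t)\,d\lambda .
\]
This makes sense also when $F$ is only rapidly decreasing in $y$. By (\ref{slow}), $\Op(F)=O(1)$, and clearly $\Op(F)J=\Op(FJ)$. We shall use the standard bound $\limsup_{t\to\infty}\|\Op(F)\|\lesssim\sup|F|$; see \cite{Zw}.

\begin{lem}\label{calc}
Let $A$ be local and $J,J'\in{\cal B}$.
\begin{description}
\item[\rm(i)] $J=O(1)$ and $[A,J]=O(t^{-1})$.
\item[\rm(ii)] If $J$ and $J'$ have disjoint supports, then $JAJ'\equiv0$.
\item[\rm(iii)] If $A$ binds $\{j,l\}$ and $J=0$ for $|y_j-y_l|<\delta$, then $AJ\equiv JA\equiv0$.
\end{description}
In {\rm(ii)} and {\rm(iii)}, $J$ or $J'$ may be replaced by $\Op(F)$ if the $y$-support of $F$ has the property required. Also, $[\Op(F),J]=O(t^{-1})$.
\end{lem}

\pf The operator $J$ is an integral of the translations $e^{i\lambda\cdot Z/t}$ against a measure with finite moments. So (\ref{slow}) gives $J=O(1)$. Taylor's formula for $e^{i\lambda\cdot Z/t}Ae^{-i\lambda\cdot Z/t}$ yields
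\begin{equation}\label{taylor}
JA=\sum_{|\alpha|<n}\frac{t^{-|\alpha|}}{\alpha!}(\operatorname{ad}_Z^\alpha A)\,\partial^\alpha J+O(t^{-n}),
\end{equation}
which proves (i) and (ii). For (iii), write $J=|y_j-y_l|^{2n}J_n$ with $2n>d$. Then $J_n$ is again the Fourier transform of a measure with finite moments, and $AJ\equiv t^{-2n}(A|Z_j-Z_l|^{2n})J_n=O(t^{-2n})$.

For the last statements, expand $F$ in a Fourier series and multiply by cut-off functions. This writes $\Op(F)$ as a rapidly convergent sum of products $f(q)\varphi(Z/t)$, with $f$ and $\varphi$ supported near the projections of $\supp F$. Each $f(q)$ is local. \eop

We next record an elementary inequality. Let $X=X\one_E$ be bounded, with range in $\HH^\infty$, and let $\Theta=\one(H'>E+1)$. Then $(E+1)\|\Theta X\|\le\|\Theta H'X\|\le E\|\Theta X\|+\|H'X-XH\|$, so that
\begin{equation}\label{gap}
\|\one(H'>E+1)X\|\le\|H'X-XH\| .
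\end{equation}
The same holds with both Hamiltonians replaced by $q_\tot$.

\begin{lem}\label{energy}
Suppose that $J\in{\cal B}$ vanishes for $|y_j-y_l|<\delta$ whenever $\{j,l\}$ is exceptional. Then $J\one_E=\one'_{E+1}J\one_E+O(t^{-1/2})$.
\end{lem}

\pf By Lemma \ref{calc}, $H'J-JH$ and $[q_\tot,J]$ are $O(t^{-1})$. Apply (\ref{gap}) to $X=\chi_tJ\one_E$, and then use (\ref{interp}). \eop

By (\ref{pos}) we can fix $c_0\in(0,1)$ such that $H_C\ge E+2$ on the subspace $q_C\le c_0$, for every $C$. Each point $y$ determines a \emph{coincidence partition}, in which $j$ and $l$ are together if and only if $y_j=y_l$. Let $\Sigma$ be the closed set of those $(q,y)$ for which $q_\tot\le E$ and $q_C\ge c_0$ for each cluster $C$ of the coincidence partition of $y$.

\begin{thm}\label{shell}
If a symbol $F$ vanishes near $\Sigma$, then $\one_E\Op(F)\equiv0$ and $\Op(F)\one_E\equiv0$.
\end{thm}

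\pf By (\ref{taylor}), we have $\Op(F)\equiv\Op(F)fJ\equiv Jf\Op(F)$ if $f(q)$ and $J(y)$ equal $1$ near the projections of $\supp F$. The part of $F$ where $q_\tot>E$ is thus trivial. Using a partition of unity, it remains to prove
\begin{equation}\label{light}
fJ\one_E\equiv0
\end{equation}
when $f=f(q_C)$ is supported in $q_C<c_0$, and $J\in C_0^\infty$ is supported where $y_j\ne y_l$ for all $j\in C$, $l\notin C$.

Take $H'=H_C+H_{C^c}$. It commutes with $f$ and is at least $E+2$ on the range of $f$. Let $f_1,J_1$ be functions of the same kind, equal to $1$ near the supports of $f,J$. For $X=\chi_tfJ\one_E$, Lemma \ref{calc} and (\ref{taylor}) give
\[
H'X-XH\equiv f[H',J]\one_E\equiv f[H',J]\,f_1J_1\one_E .
\]
If $f_1J_1\one_E=O(t^{-\mu})$, then (\ref{gap}) and (\ref{interp}) show that $fJ\one_E=O(t^{-\mu-1/2})$. Starting from $\mu=0$, we obtain (\ref{light}) by induction. \eop

\section{A convex function with variable masses}

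This section is purely geometric. We fix the cube ${\cal Q}=[c_0/(3N),E+3]^N$. For a partition $a$, define $(q^a,y^a)$ by
\[
q^a_j=q_C/|C|,\qquad y_j^a=Y_C:=q_C^{-1}\sum_{l\in C}q_ly_l\qquad(j\in C\in a).
\]
A real function $F\in C^\infty({\cal Q}\times\R^{dN})$ is called \emph{$\delta$-admissible} if
\[
F(q,y)=F(q^a,y^a)\quad\text{whenever all clusters of $a$ have diameter $<\delta$ at $y$}.
\]
It is \emph{admissible} if this holds for some $\delta>0$. Put $I_a=\sum_{C\in a}q_C|Y_C|^2$ and $I=\sum_jq_j|y_j|^2$, so that
\[
I-I_a=\sum_{C\in a}\sum_{j\in C}q_j|y_j-Y_C|^2 .
\]
The following construction is that of Graf \cite{Gr}, in the form given in \cite{DG}, with $q$ as a parameter.

\begin{lem}\label{graf}
For each $r>0$ there are admissible functions $R$ and $\theta_a\ge0$ such that
\[
\sum_a\theta_a=1,\qquad 0\le R-I\le1,\qquad \nabla_yR=\sum_a\theta_a\nabla_yI_a,\qquad R''\ge\sum_a\theta_aI_a'' .
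\]
On $\supp\theta_a$, the clusters of $a$ have diameter at most $r$, and $I-I_a\le1$.
\end{lem}

\pf Let $\varepsilon>0$ be small, and let $|a|$ be the number of clusters of $a$. Take independent random variables $\nu_a\in[\varepsilon^{|a|},2\varepsilon^{|a|}]$ with smooth densities. Let $R$ be the expectation of $\max_a(I_a+\nu_a)$, and let $\theta_a$ be the probability that $a$ attains the maximum. Then $R=\Phi((I_a)_a)$, where $\Phi$ is smooth and convex and $\partial_a\Phi=\theta_a$. This gives the four displayed relations.

Suppose that $a$ attains the maximum. Comparison with the finest partition gives $I-I_a\le2\varepsilon^{|a|}$, which proves the last assertion. Suppose also that $a$ splits a pair with $|y_j-y_l|<\delta:=\varepsilon^{N/2}$. Merging the two clusters concerned, we get a partition $b$ with
\[
I-I_b\le\text{const.}\,\varepsilon^{|a|}<\varepsilon^{|a|-1}-2\varepsilon^{|a|}\le\nu_b-\nu_a .
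\]
Thus $I_b+\nu_b>I_a+\nu_a$, a contradiction. Consequently, if the clusters of a partition $a'$ have diameter $<\delta$, only partitions coarser than $a'$ can attain the maximum, both at $(q,y)$ and at $(q^{a'},y^{a'})$. For those partitions $I_a$ has the same value at the two points. Hence $R$ and $\theta_a$ are $\delta$-admissible. \eop

\begin{lem}\label{test}
\begin{description}
\item[\rm(i)] Every real $\varphi\in C_0^\infty(\R^{dN})$ is a uniform limit of admissible functions whose $y$-supports lie in any prescribed neighborhood of $\supp\varphi$.
\item[\rm(ii)] Let $f$ be admissible with compact support, and let $v_0>0$. There are admissible $G,G_1$ with compact support such that, for all $(q,y)$ and all $|u|\le v_0$,
\begin{equation}\label{dom}
|f''[u-y]|\le s(q,y,u):=G''[u-y]+\nabla_yG_1\cdot(u-y).
\end{equation}
\end{description}
\end{lem}

\pf For (i), take $\sum_a\theta_a\,\varphi(y^a)$ and let $r\to0$.

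For (ii), let $f$ be $\delta$-admissible and use Lemma \ref{graf} with $r<\delta$. Near a point where $\theta_a\ne0$ we have $f=f(q^a,y^a)$, so $|f''[v]|\lesssim I_a''[v]$ there. Hence $|f''[v]|\le\lambda R''[v]$ for some constant $\lambda$. Next,
\[
\nabla_yR\cdot(u-y)\le\sum_a\theta_a(\text{const.}\,I_a^{1/2}-2I_a)\le-1\qquad\text{when }R\ge L,
\]
if $L$ is large. We also take $L$ so large that $R<L$ on $\supp f$.

Let $\zeta$ be smooth, with $\zeta(\tau)=\tau$ for $\tau\le L+1$ and $\zeta(\tau)=0$ for $\tau\ge L+2$. Let $\zeta_1$ be smooth and non-increasing, constant for $\tau\le L$, zero for large $\tau$, with $\zeta_1'=-1$ on $[L+1,L+2]$. Then $G=\lambda\zeta(R)$ and $G_1=\lambda_1\zeta_1(R)$ satisfy (\ref{dom}) for large $\lambda_1$. \eop

\section{Heisenberg derivatives}

Here we quantize the admissible functions and show that, to leading order, they evolve as if all nearby particles were a single free particle.

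Let $F$ be $\delta$-admissible with compact support, and put $\delta_0=\delta/(10N)$. Choose smooth non-negative functions on $\R^d$ with $\varphi_0^2+\varphi_1^2=1$, $\varphi_1(v)=1$ for $|v|\le\delta_0$, and $\varphi_1(v)=0$ for $|v|\ge2\delta_0$. For a graph $g$ with vertices $1,\dots,N$, put
\[
J_g=\prod_{\{j<l\}\in g}\varphi_1(y_j-y_l)\prod_{\{j<l\}\notin g}\varphi_0(y_j-y_l),\qquad\text{so that}\quad\sum_gJ_g^2=1 .
\]
Let $a=a(g)$ be the partition into the connected components of $g$. Let ${\cal O}_g$ be the open set where the edges of $g$ have length $<4\delta_0$ and all other pairs have distance $>\delta_0/3$. On ${\cal O}_g$ the clusters of $a$ have diameter $<\delta$. Choose $\tilde J_g\in{\cal B}$ supported in ${\cal O}_g$ and equal to $1$ near $\supp J_g$.

Fix $\beta\in C_0^\infty((c_0/3,E+3))$ with $0\le\beta\le1$ and $\beta=1$ on $[c_0/2,E+2]$. Define
\[
F_a=F(q^a,y^a)\prod_{C\in a}\beta(q_C),\qquad F^\sharp=\sum_gJ_g^2F_{a(g)},\qquad Q(F)=\Op(F^\sharp).
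\]
Note that $F^\sharp$ is a symbol. It is smooth up to $q_j=0$, since only the totals $q_C$ occur in denominators.

We also need a quantization in the external variables of $a$. For $\mu=(\mu_C)_{C\in a}\in\R^{d|a|}$, let $T_\mu$ be the substitution $\xi_j\mapsto\xi_j-\eta_j\mu_C$ $(j\in C)$. By (\ref{coord}), it shifts $\xi_C$ by $-\mu_C$ and fixes the internal variables. With $\hat F_a$ denoting the Fourier transform in $(Y_C)_{C\in a}$, put
\begin{equation}\label{ext}
\Op_a(F)=\int t^{d|a|}\hat F_a(q,t\mu)\,\zeta(\mu)\,T_\mu\,d\mu ,
\end{equation}
where $\zeta\in C_0^\infty(\{|\mu|<c_0/10\})$ equals $1$ near $0$. This operator is tempered, is $O(1)$, and commutes with every $M_C^2$, $C\in a$. It is $\Op$ of a function that differs from $F_a$ by $O(t^{-\infty})$ in the Schwartz topology of the variables $Y_C$. Hence
\begin{equation}\label{same}
\Op_a(F)\tilde J_g\equiv\Op(F_a\tilde J_g).
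\end{equation}
Definition (\ref{ext}) does not require admissibility. For a polynomial $s=\sum u^\alpha s_\alpha(q,y)$ in $u$, we set $\Op_a(s)=\sum u^\alpha\Op_a(s_\alpha)$, where $u_j$ is now the local operator $u_C$ of (\ref{vel}) for $j\in C$.

On $\Ran\one^a_{E+1}$ the joint spectrum of $(\xi_C,M_C^2)_{C\in a}$ lies in a compact set with $c_0\le q_C\le E+1$. Fix $v_0$ so that $|u|\le v_0$ near these sets, for all $a$. For fixed values of the $M_C^2$, the operator $\Op_a(s)$ is an ordinary semiclassical operator in the variables $\xi_C$, with parameter $1/t$. (The Jacobian factor changes it only by $O(t^{-1})$.) The calculus and the sharp G\aa rding inequality \cite[Chapter 4]{Zw} therefore give the following for real $s$, as forms on $\Ran\one_{E+1}^a$:
\begin{equation}\label{gard}
\begin{gathered}
\|\Op_a(s)\|\lesssim1,\qquad\|\operatorname{Im}\Op_a(s)\|\lesssim t^{-1},\\
s\ge0\text{ for }|u|\le v_0\quad\Longrightarrow\quad\operatorname{Re}\Op_a(s)\ge-\text{const.}\,t^{-1}.
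\end{gathered}
\end{equation}

\begin{thm}\label{deriv}
Suppose that $F$ vanishes near $\{y_j=y_l\}$ for every exceptional pair. For $\psi\in\Ran\one_E$ and $\phi\in\Ran\one'_E$, put
\[
\psi_t=e^{-itH}\psi,\quad\phi_t=e^{-itH'}\phi,\quad\psi^g=\one^a_{E+1}J_g\psi_t,\quad\phi^g=\one^a_{E+1}J_g\phi_t .
\]
Then, up to errors bounded by {\rm const.}$\,t^{-3/2}\|\phi\|\|\psi\|$,
\begin{align*}
\frac d{dt}\langle\phi_t,Q(F)\psi_t\rangle&=\frac1t\sum_g\langle\phi^g,\Op_a(\nabla_yF\cdot(u-y))\psi^g\rangle,\\
\frac{d^2}{dt^2}\langle\phi_t,tQ(F)\psi_t\rangle&=\frac1t\sum_g\langle\phi^g,\Op_a(F''[u-y])\psi^g\rangle .
\end{align*}
The sums run over the graphs for which $a=a(g)$ splits all exceptional pairs, so that $H'_a=H_a$.
\end{thm}

\pf We prove the second formula; the first is obtained in the same way with one derivative. If $a$ does not split some exceptional pair, then $F_a=0$. Step 2 below then shows that $g$ contributes nothing.

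{\it Step 1. $F^\sharp=F_{a(g)}$ near every $(q,y)\in\Sigma$ with $y\in{\cal O}_g$.} Let $b$ be the coincidence partition of $y$, and let $(q',y')$ be close to $(q,y)$. Let $g'$ be any graph with $y'\in{\cal O}_{g'}$. Then $a'=a(g')$ is coarser than $b$. By the definition of $\Sigma$, all factors $\beta$ in $F_b$ and $F_{a'}$ equal $1$ at $q'$. At $y'^{\,b}$ the clusters of $a'$ have diameter $<\delta$, so admissibility gives $F_b=F_{a'}$ at $(q',y')$. This applies to $g$ and to every graph contributing to $F^\sharp$. Since $\sum J_{g'}^2=1$, the claim follows.

{\it Step 2. Reduction to $H_a$.} Let $DA=\partial_tA+i(H'A-AH)$, and let $D_a$ be the same derivation with $H_a$ in both places. The derivative to be computed is $\langle\phi_t,D^2(tQ(F))\psi_t\rangle$, up to a rapidly decreasing error. The operator $\one'_ED^2(tQ(F))J_g$ is a linear combination of terms
\[
\one_E'\,H'^{\,n_1}\,\partial_t^{n_2}(tQ(F))\,H^{n_3}J_g .
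\]
We transform each of them modulo $\equiv$. By Lemma \ref{calc}(ii), we may insert $\tilde J_g$ in front of $H^{n_3}$. A time derivative acts on a symbol as $-t^{-1}y\cdot\nabla_y$, and $\one'_E$ commutes with $H'$. So Step 1, Theorem \ref{shell} and (\ref{same}) allow us to replace $Q(F)$ by $\Op_a(F)$. The middle factor now has a symbol supported in ${\cal O}_g$. By Lemma \ref{calc}(iii), we may replace $H$ and $H'$ by $H_a$. Finally we remove $\tilde J_g$. Thus
\[
\one'_ED^2(tQ(F))J_g\equiv\one'_ED_a^2(t\Op_a(F))J_g .
\]

{\it Step 3. The derivative for $H_a$.} By (\ref{mass}), $H_a=\omega(\xi_a)$, where $\xi_a=(\xi_C)_{C\in a}$ and the $M_C^2$ are parameters. Hence
\[
[H_a,T_\mu]=(\omega(\xi_a)-\omega(\xi_a-\mu))T_\mu,\qquad
\omega(\xi_a)-\omega(\xi_a-\mu)=\sum_Cu_C\cdot\mu_C+O(|\mu|^2).
\]
On the support of the kernel in (\ref{ext}), the remainder is $|\mu|^2$ times a uniformly tempered operator. So $D_a$ acts on that kernel as $\partial_t+i\sum u_C\cdot\mu_C+O(|\mu|^2)$. Each factor $\partial_t$ or $\mu$ gains $t^{-1}$. The leading part is the Fourier transform of
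\[
(\partial_t+u\cdot\nabla_x)^2\,[tF_a(q,x/t)]=t^{-1}F_a''[u-x/t].
\]
Therefore $D_a^2(t\Op_a(F))=t^{-1}A+O(t^{-2})$, where $A=\Op_a(F''[u-y])$.

{\it Step 4. Conclusion.} By (\ref{same}), $A\tilde J_g$ is, modulo $\equiv$, a sum of local operators multiplied by operators $\Op(\cdot)$. Its commutator with $J_g$ is thus $O(t^{-1})$, and $AJ_g^2=J_gAJ_g+O(t^{-1})$. We insert $\sum_gJ_g^2=1$ in front of $\psi_t$. By Lemma \ref{energy}, we may replace $J_g\phi_t$ and $J_g\psi_t$ by $\phi^g$ and $\psi^g$, at a cost $O(t^{-1/2})$ in each matrix element of $A$. \eop

\section{Asymptotic velocities}

The convexity of Section 4 now yields the following result.

\begin{thm}\label{av}
\begin{description}
\item[\rm(i)] There is a spectral measure $P$ on $\R^{dN}$, commuting with $H$ and $\xi_\tot$, such that
\[
\mathop{\text{\rm s-lim}}_{t\to+\infty}e^{itH}\varphi(Z/t)e^{-itH}=\int\varphi\,dP
\]
for all bounded continuous $\varphi$.
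\item[\rm(ii)] Let $P'$ be the corresponding measure for $H'$. Let $O$ be the set where $y_j\ne y_l$ for all exceptional pairs. Then $e^{itH'}e^{-itH}P(O)$ converges strongly as $t\to+\infty$. The limit maps $\Ran P(B)$ unitarily onto $\Ran P'(B)$ for every Borel set $B\subset O$.
\end{description}
\end{thm}

We first prove the existence of one family of limits.

\begin{lem}\label{ds}
If $\varphi\in C_0^\infty(O)$, then $e^{itH'}\varphi(Z/t)e^{-itH}$ converges strongly.
\end{lem}

\pf It suffices to treat real $\varphi$ and vectors $\psi\in\Ran\one_{E-1}$ with $E$ large. Let $f$ be admissible, with compact support lying over $O$. Take $G,G_1,s$ from Lemma \ref{test}(ii), and use one $\delta$ for all three functions. By (\ref{dom}) and (\ref{gard}), we can choose the constant in
\[
K_a=\operatorname{Re}\Op_a(s)+\text{const.}\,t^{-1}
\]
so that $K_a\ge\pm\operatorname{Re}\Op_a(f''[u-y])$ on $\Ran\one^a_{E+1}$. In particular, $K_a\ge0$.

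Apply Theorem \ref{deriv} with both Hamiltonians equal to $H$. The function
\[
\operatorname{Re}\Big(\frac d{dt}\langle\psi_t,tQ(G)\psi_t\rangle+\langle\psi_t,Q(G_1)\psi_t\rangle\Big)
\]
is bounded by const.$\,\|\psi\|^2$, by the first formula there. Its derivative is $t^{-1}\sum_g\langle\psi^g,K_a\psi^g\rangle$, up to an integrable error. Hence
\begin{equation}\label{prop}
\int_1^\infty\sum_g\langle\psi^g,K_a\psi^g\rangle\,\frac{dt}t\lesssim\|\psi\|^2 .
\end{equation}
The same estimate holds for $H'$ and $\phi\in\Ran\one'_E$.

Now put $\Gamma(t)=\one'_Ee^{itH'}\,tQ(f)\,e^{-itH}\psi$. In the second formula of Theorem \ref{deriv} for $f$, only graphs with $H_a'=H_a$ occur. For these the form $K_a$ is the same for both Hamiltonians. The Schwarz inequality for $K_a$, together with (\ref{prop}) for $\phi$, gives
\[
\|\dot\Gamma(t_2)-\dot\Gamma(t_1)\|\lesssim
\Big(\int_{t_1}^{t_2}\sum_g\langle\psi^g,K_a\psi^g\rangle\frac{dt}t\Big)^{1/2}+t_1^{-1/2}\|\psi\| .
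\]
So $\dot\Gamma(t)$ converges, and therefore $\Gamma(t)/t$ converges.

By Lemma \ref{test}(i), we can choose $f$ uniformly close to $\varphi$, and we may take $\delta$ as small as we please. Then $f^\sharp$ is uniformly close to the symbol $\varphi\sum_gJ_g^2\prod_{C\in a(g)}\beta(q_C)$, which equals $\varphi$ near $\Sigma$. By Theorem \ref{shell}, $\limsup_t\|(Q(f)-\varphi(Z/t))\one_E\|$ is as small as we please. Thus $\one'_Ee^{itH'}\varphi(Z/t)e^{-itH}\psi$ converges. Lemma \ref{energy} allows us to drop $\one'_E$. \eop

\noindent{\bf Proof of Theorem \ref{av}.} Take first $H'=H$. Lemma \ref{energy} shows that the part of $\varphi(Z/t)\psi_t$ outside $\HH$ tends to zero. The limits of Lemma \ref{ds} therefore define a $*$-homomorphism on the continuous functions vanishing at infinity. It commutes with $e^{isH}$ and with $\xi_\tot$, since a fixed shift of $t$ or of $Z$ does not affect the limits.

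No mass is lost at infinity. Indeed, let $\varphi\in C_0^\infty$, $\varphi(0)=1$, and $\psi\in\Ran\one_E$. Lemma \ref{calc}(i), with the parameter $LT$ in place of $t$, gives
\[
\big|\tfrac d{dt}\langle\psi_t,\varphi(Z/LT)\psi_t\rangle\big|\lesssim(LT)^{-1}.
\]
Integrating over $[0,T]$, we see that $\lim_{T\to\infty}\langle\psi_T,\varphi(Z/LT)\psi_T\rangle$ tends to $\|\psi\|^2$ as $L\to\infty$. This proves (i).

By (i) and Lemma \ref{ds}, $e^{itH'}e^{-itH}\int\varphi\,dP$ converges for $\varphi\in C_0^\infty(O)$. Hence the limit in (ii) exists, is isometric on $\Ran P(O)$, and intertwines $P$ with $P'$. Interchanging $H$ and $H'$ gives its inverse. \eop

\section{States with equal asymptotic velocities}

Let ${\cal D}=\{y_1=\dots=y_N\}$. Let $\Pi$ be the projection onto the pure point subspace of $M^2$, and let $u$ be the velocity (\ref{vel}) of the whole system. Our goal in this section is the following theorem. Its proof is a time-averaged version of the reasoning behind the Mourre estimate \cite{FH}.

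\begin{thm}\label{bound}
$P({\cal D})=\Pi$. On $\Ran\Pi$ we have $\int\varphi\,dP=\varphi(u,\dots,u)$.
\end{thm}

We begin with a virial identity. Write $\diam_C=\max_{j,l\in C}|Z_j-Z_l|$.

\begin{lem}\label{virial}
For each cluster $C$ there is a local operator $B_C$ with the following properties.
\begin{description}
\item[\rm(i)] For any partition $a$, the difference $B_{\{1,\dots,N\}}-\sum_{C\in a}B_C$ is a sum of operators, each binding a pair split by $a$.
\item[\rm(ii)] For $r\ge1$ there is a tempered operator $A_r$, acting on the particles in $C$, such that
\begin{gather*}
|\langle v,A_rv\rangle|\lesssim r,\\
|\langle v,(i[H_C,A_r]-B_C+q_C|u_C|^2)v\rangle|\lesssim\|\one(\diam_C\ge r)v\|+r^{-1},
\end{gather*}
uniformly for $v$ in any bounded subset of $\HH^\infty$.
\end{description}
\end{lem}

\pf Let $S,S'$ run over the one- and two-element subsets of $C$, and let $Z_S$ be the mean of the $Z_j$, $j\in S$. Put
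\[
e_{\{j\}}=h_j,\quad e_{\{j,l\}}=W_{jl},\qquad \pi_{\{j\}}=(-h_j,k_j),\quad\pi_{\{j,l\}}=(-W_{jl},0).
\]
Then $\sum_Se_S=H_C$ and $\sum_S\pi_S=q_Cu_C$. Define $B_C=i[H_C,\sum_SZ_S\cdot\pi_S]$. Since $W_{jl}$ commutes with $k_j+k_l$, and commutators are antisymmetric,
\begin{align*}
B_C={}&\sum_{S,S'}i[e_S,Z_{S'}]\cdot\pi_{S'}+\sum_{j<l}(Z_j-Z_l)_\perp\cdot i[W_{jl},k_j]\\
&-\frac12\sum_{S,S'}(Z_{S'}-Z_S)_1\,i[e_S,e_{S'}].
\end{align*}
Here the subscripts $1$ and $\perp$ denote the first component and the remaining ones. Terms with $S\cap S'=\emptyset$ vanish. In the other terms, $Z_{S'}-Z_S$ is a combination of differences within $S$ or within $S'$. By Lemma \ref{local}, every term is local and binds each pair occurring in it. This proves (i).

By (\ref{coord}), $\sum_{l\in C}\eta_lZ_l$ is $i\nabla_{\xi_C}$ at fixed internal variables. So $i[H_C,\sum_l\eta_lZ_l]=u_C$ by (\ref{mass}). As $q_Cu_C$ commutes with $H_C$, we get
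\[
i[H_C,A]=B_C-q_C|u_C|^2,\qquad A:=\sum_S\sum_{l\in C}\eta_l(Z_S-Z_l)\cdot\pi_S .
\]
We can write $A=T_0+\sum T_{jl}\cdot(Z_j-Z_l)$ with local $T_0,T_{jl}$.

We now use the calculus of Section 3 for the subsystem $C$, with $r$ in place of $t$. Let $K,K_0$ be smooth, compactly supported functions of the differences $y_j-y_l$. Choose them so that $K_0=1$ where all differences have length at most $1$, and $K=1$ near $\supp K_0$. Put $A_r=A\chi_rK\chi_r$. Since $(Z_j-Z_l)K$ is $r$ times an element of ${\cal B}$, we have $A_r=O(r)$. For the same reason, Lemma \ref{calc} gives $A[H_C,K]=O(1)$ and $A[H_C,K]K_0\equiv0$. Therefore
\[
i[H_C,A_r]\equiv(B_C-q_C|u_C|^2)K+iA[H_C,K]\equiv B_C-q_C|u_C|^2+O(1)(1-K_0),
\]
which proves (ii). \eop

From now on we fix $\psi\in\Ran P({\cal D})\cap\Ran\one_E$ and put $\psi_t=e^{-itH}\psi$. Fix a free ultrafilter on $\mathbb N$. For a bounded function $\alpha(L,t)$, define
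\[
\Lim\alpha=\lim_L\,\lim_T\,\frac1T\int_T^{2T}\alpha(L,t)\,dt ,
\]
where both limits are taken along the ultrafilter. With the functions $J_g$ of Section 5 for $\delta_0=1$, set
\[
v^g=\chi_LJ_g(Z/L)\psi_t,\qquad\rho_g(A)=\Lim\,\langle v^g,Av^g\rangle .
\]
We apply Section 3 with $L$ in place of $t$. It shows that the vectors $v^g$ stay in a bounded subset of $\HH^\infty$, so $\rho_g$ is defined for bounded and for tempered $A$. It also shows that $(i\partial_t-H_a)v^g$ and $(1-\one^a_{E+1})v^g$ tend to zero in $\HH^\infty$ as $L\to\infty$, uniformly in $t$. Here $a=a(g)$. Together with Lemma \ref{calc}, this gives the following properties.
\begin{description}
\item[\rm(a)] $\rho_g([H_a,A])=0$ for tempered $A$, and $\rho_g(e^{isH_a}Ae^{-isH_a})=\rho_g(A)$ for bounded $A$.
\item[\rm(b)] $\Lim\langle\psi_t,A\psi_t\rangle=\sum_g\rho_g(A)$ for local $A$. Moreover, $\rho_g(A)=0$ if $A$ binds a pair split by $a$.
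\item[\rm(c)] The restriction of $\rho_g$ to functions of the commuting operators $(\xi_C,M_C^2)_{C\in a}$ is given by a measure $\nu_g$ with compact support.
\end{description}
We also have
\begin{equation}\label{tight}
\lim_{r\to\infty}\Lim\|\one(\diam_C\ge r)v^g\|^2=0\qquad(C\in a).
\end{equation}
Indeed, on $\supp J_g(Z/L)$ the inequality $\diam_C\ge r$ forces $r/N\le|Z_j-Z_l|\le2L$ for some edge of $g$. The function $\sigma(r)=\Lim\|\one(|Z_j-Z_l|<r)\psi_t\|^2$ is bounded and increasing. The contribution of this edge is at most $\sigma(\infty)-\sigma(r/N)$, which tends to zero.

\begin{lem}\label{equal}
On $\supp\nu_g$, all the velocities $u_C$, $C\in a$, are equal.
\end{lem}

\pf By (a), (\ref{tight}) and Lemma \ref{virial}(ii) with $r\to\infty$, we have $\rho_g(B_C)=\rho_g(q_C|u_C|^2)$ for $C\in a$.

Next apply Lemma \ref{virial}(ii) to the whole system, with $v=\psi_t$, $r=\varepsilon T$ and $T\le t\le2T$. The mean of $\langle\psi_t,i[H,A_r]\psi_t\rangle$ over this interval is $O(\varepsilon)$. Since $\psi\in\Ran P({\cal D})$, Theorem \ref{av} gives $\one(\diam\ge\varepsilon T)\psi_t\to0$. As $\varepsilon$ is arbitrary,
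\[
\Lim\langle\psi_t,(B_{\{1,\dots,N\}}-q_\tot|u|^2)\psi_t\rangle=0 .
\]
Put $\bar u=q_\tot^{-1}\sum_{C\in a}q_Cu_C$. By (\ref{vel}), $u-\bar u$ is a sum of operators binding pairs split by $a$. So (b) and Lemma \ref{virial}(i) turn the last identity into
\[
0=\sum_g\rho_g\Big(\sum_{C\in a}q_C|u_C|^2-q_\tot|\bar u|^2\Big)=\sum_g\int\sum_{C\in a}q_C|u_C-\bar u|^2\,d\nu_g .
\]
All terms are non-negative, and the lemma follows. \eop

\begin{lem}\label{pp}
For $C\in a$, the distribution of $M_C^2$ under $\nu_g$ is pure point.
\end{lem}

\pf We regard operators on $\HH^C$ as operators on $\HH$. There is a trace class operator $\gamma\ge0$ on $\HH^C$ with $\rho_g(A)=\operatorname{tr}\gamma A$ for compact $A$. We claim that this identity holds for all bounded $A$.

Let $K$ and $\chi_r$ be as in the proof of Lemma \ref{virial}, and put $v'=\chi_rK(Z/r)v^g$. By (\ref{tight}), $\Lim\|v^g-v'\|^2<\varepsilon$ if $r$ is large. For fixed $r$, the functions $v'$ are supported over a fixed compact subset of $\M^C$, and $(Z_j-Z_l)v'$ is bounded in norm for $j,l\in C$. These differences span the derivatives in the internal variables of $C$. By Rellich's theorem, there is a projection $\Theta$ of finite rank on $\HH^C$ with $\|(1-\Theta)v'\|^2<\varepsilon$ for all $L,t$. Hence $\rho_g(1-\Theta)\le4\varepsilon$, which proves the claim.

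Let $\Theta_c$ be the projection onto the continuous subspace of $M_C^2$, and let $A=A\Theta_c$ be compact. The RAGE theorem \cite[Theorem 5.8]{CFKS} states that
\[
\Big\|\frac1\tau\int_0^\tau e^{isM_C^2}Ae^{-isM_C^2}\,ds\Big\|\to0\qquad(\tau\to\infty).
\]
By (\ref{mass}), conjugating $A$ by $e^{isH_a}$ is the same as conjugating it by $e^{isM_C^2/2q_C}$. Since $\rho_g$ is concentrated on $q_C\le E+1$, property (a) gives $\operatorname{tr}\gamma A=0$. Thus $\operatorname{tr}\gamma\Theta_c=0$, and the measure $f\mapsto\operatorname{tr}\gamma f(M_C^2)$ is pure point. \eop

\noindent{\bf Proof of Theorem \ref{bound}.} Put $M_a^2=2q_\tot H_a-|k_\tot|^2$. If all $u_C$ equal $(-\alpha_1,\alpha_\perp)$, then (\ref{vel}) gives
\[
M_C^2=q_C^2(2\alpha_1-|\alpha_\perp|^2),\qquad M_a^2=q_\tot^2(2\alpha_1-|\alpha_\perp|^2).
\]
So Lemma \ref{equal} shows that $M_a^2=(\sum_{C\in a}M_C)^2$ on $\supp\nu_g$. By Lemma \ref{pp}, $M_a^2$ has a pure point distribution under $\nu_g$. Since $M^2$ is local and conserved, (b) gives
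\[
\langle\psi,(M^2)^n\psi\rangle=\sum_g\int(M_a^2)^n\,d\nu_g\qquad(n=0,1,2,\dots).
\]
All measures involved have compact support. So the spectral measure of $M^2$ in the state $\psi$ is the sum of these distributions, and it is pure point. The vectors $\psi$ considered are dense in $\Ran P({\cal D})$. Hence $P({\cal D})\le\Pi$.

Conversely, let $M^2\psi=\mu\psi$. Then $e^{-itH}\psi=e^{-it\omega}\psi$, where $\omega=(|k_\tot|^2+\mu)/(2q_\tot)$. For every $\lambda\in\R^{dN}$, the operator $e^{it\omega}e^{i\lambda\cdot Z/t}e^{-it\omega}$ converges strongly on $\HH$ to $e^{i\lambda\cdot\nabla\omega}$, as one checks on $C_0^\infty(\M^N)$. Since $\nabla_{\xi_j}\omega=u$ for all $j$, we get $\int\varphi\,dP\,\psi=\varphi(u,\dots,u)\psi$. In particular, $\Pi\le P({\cal D})$. \eop

\section{Completeness of the wave operators}

We are now ready to put the pieces together.

\medskip
\noindent{\bf Proof of Theorem \ref{main}.} Let ${\cal Y}_a$ be the set of points whose coincidence partition is $a$. These sets are disjoint and cover $\R^{dN}$, so
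\begin{equation}\label{sum}
\HH=\bigoplus_a\Ran P({\cal Y}_a).
\end{equation}
Let $P_a$ be the measure of Theorem \ref{av} for $H_a$. It is the tensor product of the measures for the clusters of $a$. Apply Theorem \ref{bound} to each cluster. It shows that $\Pi_a$ is the projection that $P_a$ assigns to the set where the $y_j$ agree within each cluster, and that on $\Ran\Pi_a$ their common value is $u_C$.

On an eigenspace of $M_C^2$, the velocity $u_C$ is an injective function of $\xi_C$, because $M_C^2>0$. Different clusters therefore have different velocities for almost all external momenta. Consequently $P_a({\cal Y}_a)=\Pi_a$. Theorem \ref{av}(ii), for the pair $H_a$, $H$, now shows that $\Omega_a^+$ exists and has range $\Ran P({\cal Y}_a)$. By (\ref{sum}), the ranges are orthogonal and span $\HH$.

Complex conjugation in momentum space reverses time and replaces $V_{jl}(r)$ by $V_{jl}(-r)$. The Assumption is preserved, so the statements for $t\to-\infty$ follow.

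Thus $\Omega^\pm=\bigoplus_a\Omega_a^\pm$ are unitary maps of $\bigoplus_a\Ran\Pi_a$ onto $\HH$, and the scattering operator $(\Omega^+)^*\Omega^-$ is unitary. The wave operators intertwine $(H_a,\xi_\tot)$ with $(H,\xi_\tot)$, and hence $M_a^2$ with $M^2$. Suppose that $a$ has at least two clusters. On each product of eigenspaces, $M_a^2$ is then multiplication by a non-constant real analytic function of the external momenta, so it is absolutely continuous. The remaining channel is the pure point subspace of $M^2$. Hence $M^2$ has no singular continuous spectrum. \eop

\end{document}
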